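# An unbounded multiplicity result for steady Navier–Stokes flows driven by a sliding wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet problem for the stationary Navier–Stokes equations in an arbitrary smooth bounded domain of $\mathbb R^2$ or $\mathbb R^3$. For every integer $n$ and every open piece of the boundary, we construct a smooth tangential wall velocity, supported in that piece, which sustains at least $n$ smooth steady flows without any body force. The multiplicity survives small perturbations of the data. Thus uniqueness fails in every closed container, including the disk and the ball, which answers a question of Maz'ya.

## 1. Introduction

This paper is concerned with the number of solutions of the problem

$$
\begin{cases}-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f,\quad \operatorname{div}u=0&\text{in }\Omega,\\ u=a&\text{on }\partial\Omega,\end{cases}\tag{1.1}
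$$

where $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, is a bounded domain of class $C^\infty$ with outer normal $\mathbf n$, $\nu>0$ and $f\in H^{-1}(\Omega)$. By a *datum* we mean a smooth field $a$ on $\partial\Omega$ with zero flux through each component of $\partial\Omega$. Solutions are weak solutions in $H^1(\Omega)$, so they are smooth in $\bar\Omega$ if $f$ is. The case of main interest is

$$f=0,\qquad a\cdot\mathbf n=0.\tag{1.2}$$

It describes a closed container whose wall slides along itself, as in a lid-driven cavity.

Since Leray [11], it is known that (1.1) has a solution, which is unique for small data. For generic data there are finitely many solutions, by Foias and Temam [6] and Saut and Temam [17]. Non-uniqueness has been established in special configurations. Velte [18] and Yudovich [19] treated the flow between infinite rotating cylinders. Yudovich [20] also gave an example in a bounded three-dimensional domain; see [7, Th. IX.2.2] for forced flows in bodies of revolution. In the plane, there is an example of Golovkin in a strip (see [8]), and a computer-assisted one of Arioli, Gazzola and Koch [2] in a square, with a force and Navier conditions. Multiple flows in driven cavities have been found numerically [1]. The recent constructions of singular steady solutions, such as [5], take place below $H^1$. Problem 67 of Maz'ya [13] asks for a proof that uniqueness for (1.1) fails for large data. It has been brought up again by Gazzola, Neustupa and Sperone [8], for simply connected domains, and by Bocchi, Gazzola and Hidalgo-Torné [4].

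Our main result, Theorem 7.1, establishes that, **in every domain, the number of solutions of (1.1) is unbounded over data satisfying (1.2)**, even if the wall is at rest outside a prescribed, arbitrarily small, open set. No symmetry or topological condition is imposed on $\Omega$. The same multiplicity can be produced on top of any given force and datum.

The proof rests on a decaying steady flow in the half-space whose Leray–Schauder index is $-1$. When a very small copy of it is attached to the wall, the existing solutions persist, but all their degrees change sign. Their sum becomes $-1$, whereas the total degree is always $+1$. Hence new solutions appear, and the operation can be repeated. The attached flows cross the wall. At the end, we cancel their normal velocity with thin oscillating layers that leave all degrees unchanged.

Several ingredients have precedents. Comparing the degree that survives a perturbation with the total degree is classical; López-Gómez and Muñoz-Hernández [12, Sect. 5] use it in this form for a singularly perturbed predator-prey model. The spatial exponents of Jeffery–Hamel flows were studied by Banks, Drazin and Zaturska [3], and Guillod and Wittwer [9] built half-plane flows near small Jeffery–Hamel flows by adjusting the boundary values. The collision of exponents found below is an absolute instability in the sense of [16], and its cause resembles the long-wave instability of Kolmogorov flows [14]. The oscillating layers exploit steady streaming [15]. They are added in small steps at separated scales, as in Nash's corrugations and Hopf's cut-off.

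Section 2 contains the abstract tools. Section 3 finds the collision of exponents. Sections 4 and 5 construct flows of index $-1$ in dimensions two and three. Section 6 deals with the normal velocity, and Section 7 proves the multiplicity theorem.

## 2. Preliminaries

Dividing $u,a$ by $\nu$ and $p,f$ by $\nu^2$, we assume that $\nu=1$. Let $D$ be $\Omega$ or $\mathbb R^d_+=\{x_d>0\}$, and let $\delta(x)=\operatorname{dist}(x,\partial D)$. We denote by $H(D)$ the completion of the solenoidal fields of $C_c^\infty(D)$ for the product $(w,v)=\int\nabla w:\nabla v$. It consists of all solenoidal fields with zero trace and gradient in $L^2$ (see [10] and [7, Ch. III]), and Hardy's inequality $\|w/\delta\|_2\le C\|\nabla w\|_2$ holds. The linearization of the equations at a field $U$ is $I+K_U$, where

$$(K_Uw,v)=-\int_D(U\otimes w+w\otimes U):\nabla v .$$

By the inequalities of Hardy and Sobolev,

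$$\|K_U\|\le C\|\delta U\|_\infty,\qquad\text{and}\qquad \|K_U\|\le C\|U\|_3\ \text{ if } d=3.\tag{2.1}$$

Thus $K_U$ is compact if $U$ is a limit, in one of these norms, of bounded fields with bounded support.

If $K$ is compact and $I+K$ is invertible, we set $\operatorname{ind}(I+K)=(-1)^m$, where $m$ is the total algebraic multiplicity of the eigenvalues of $K$ in $(-\infty,-1)$. This index is multiplicative and locally constant. The first lemma lets the space vary.

**Lemma 2.1.** *Let $K_j$ and $K$ be compact operators on separable Hilbert spaces $H_j$ and $H_\infty$, with $I+K$ invertible. Let $\mathcal D\subset H_\infty$ be a dense subspace, and let $\iota_j:\mathcal D\to H_j$ be linear, with $\|\iota_j\phi\|\to\|\phi\|$. For a bounded sequence, write $w_j\rightharpoonup w$ if $(w_j,\iota_j\phi)\to(w,\phi)$ for all $\phi\in\mathcal D$. Suppose that, along every subsequence,*

$$w_j\rightharpoonup w,\quad v_j\rightharpoonup v\quad\Longrightarrow\quad (K_jw_j,v_j)\to(Kw,v).$$

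*Then $I+K_j$ has a uniformly bounded inverse for large $j$. If the spaces are real, its index is $\operatorname{ind}(I+K)$.*

*Proof.* Let $P$ be the orthogonal projection onto a finite-dimensional $E\subset\mathcal D$ for which $\|K-PKP\|\,\|(I+K)^{-1}\|$ is small. Let $P_j$ be the projection onto $\iota_jE$. Bounded sequences have convergent subsequences in the above sense, and $w_j\rightharpoonup w$ implies $P_jw_j\rightharpoonup Pw$. Hence

$$\limsup\|K_j-P_jK_jP_j\|\le\|K-PKP\|.$$

The map $\iota_j$ takes an orthonormal basis of $E$ to an asymptotically orthonormal basis, in which the matrix of $P_jK_jP_j$ converges to that of $PKP$. So $I+P_jK_jP_j$ has the stated properties, and it is joined to $I+K_j$ by a segment of uniformly invertible operators. ∎

It clearly suffices that each $\iota_j\phi$ be defined for large $j$.

Let $A$ be a solenoidal $H^1$ extension of a datum $a$. Then $u=A+w$ solves (1.1) exactly when $w\in H(\Omega)$ is a zero of the map

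$$(\mathcal F_A(w),v)=\int_\Omega(\nabla u-u\otimes u):\nabla v-\langle f,v\rangle .$$

We have $\mathcal F_A=I+\mathcal C_A$, where $\|\mathcal C_A(w)-\mathcal C_A(w')\|\le C\|w-w'\|_4$ on bounded sets. So $\mathcal C_A$ is compact. Changing $A$ only translates $w$. By Hopf's lemma [7, Sect. IX.4], some extension satisfies $|(K_Aw,w)|\le\frac12\|w\|^2$. The zeros of $I+t\mathcal C_A$, $0\le t\le1$, are then bounded, and therefore

$$\deg(\mathcal F_A,B_R)=1\quad\text{for all large }R.\tag{2.2}$$

We say that $a$ *carries* $(k_1,\dots,k_n)$ if there are disjoint bounded open sets $O_i\subset H(\Omega)$ with $0\notin\mathcal F_A(\partial O_i)$ and $\deg(\mathcal F_A,O_i)=k_i$.

**Lemma 2.2.** *Suppose that $a$ carries $(k_1,\dots,k_n)$. Let $A$ be a smooth solenoidal extension of $a$, and let $V_j\in C^\infty(\bar\Omega)$ be solenoidal fields, whose traces are data, such that:*

(i) *$\delta V_j$ is uniformly bounded and $V_j\to0$ locally uniformly in $\Omega$;*

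(ii) *the elements $R_j$ defined by $(R_j,v)=\int(\nabla V_j-V_j\otimes V_j-A\otimes V_j-V_j\otimes A):\nabla v$ are bounded in $H(\Omega)$;*

(iii) *the operators $I+K_{V_j}$ have uniformly bounded inverses and index $\sigma$.*

*Then $a+V_j|_{\partial\Omega}$ carries $(\sigma k_1,\dots,\sigma k_n)$ for large $j$.*

*Proof.* Use (i), (ii) and (2.1), and test with compactly supported fields. This shows that $K_{V_j}$ and its adjoint tend to zero strongly, and that $R_j\to0$ weakly. Hence $T_j=(I+K_{V_j})^{-1}$ and $T_j^*$ tend strongly to $I$. So $z_j=-T_jR_j$ tends to zero weakly in $H(\Omega)$, and strongly in $L^4$. Since $\mathcal F_{A+V_j}=\mathcal F_A+K_{V_j}+R_j$,

$$T_j\mathcal F_{A+V_j}(z_j+w)=w+T_j\,\mathcal C_A(z_j+w).$$

By compactness, the right-hand side converges to $\mathcal F_A(w)$ uniformly on bounded sets. The product formula gives $\deg(\mathcal F_{A+V_j},z_j+O_i)=\sigma k_i$. ∎

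For a field $U$ on $\mathbb R^d_+$, set $U_\varepsilon(x)=\varepsilon^{-1}U(x/\varepsilon)$. Balls and annuli are intersected with $\mathbb R^d_+$. A *reversing flow* is a solution $U\in C^\infty(\overline{\mathbb R^d_+})$ of the unforced equations, with unrestricted boundary values, such that:

(R1) as $\varepsilon\to0$, $U_\varepsilon\to0$ in $H^2(1<|x|<2)$, and $\sum_{j\le2}|x|^j|\nabla^jU_\varepsilon|$ is bounded in $L^2(B_1)$;

(R2) $I+K_U$ is invertible on $H(\mathbb R^d_+)$ and has index $-1$.

By (R1), $|x||U(x)|\to0$ at infinity, so $K_U$ is compact. We shall use reversing flows in truncated form.

**Lemma 2.3.** *Let $U$ be a reversing flow and $0<r_0<1$. There are smooth $\hat U_\varepsilon,\hat p_\varepsilon$, depending smoothly on $\varepsilon$ and vanishing for $|x|\ge r_0$, such that $\operatorname{div}\hat U_\varepsilon=0$ and $\|(1+|x|)(\hat U_\varepsilon-U_\varepsilon)\|_\infty\to0$. Moreover, the function*

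$$m_\varepsilon=\sum_{j\le2}|x|^j|\nabla^j\hat U_\varepsilon|+|x|^2|\nabla\hat p_\varepsilon|+|x|\,\big|-\Delta\hat U_\varepsilon+\hat U_\varepsilon\cdot\nabla\hat U_\varepsilon+\nabla\hat p_\varepsilon\big|$$

*is bounded in $L^2$, and tends to zero in $L^2(|x|>r)$ for every $r>0$.*

*Proof.* Let $\chi$ be a cut-off equal to $1$ for $|x|\le r_0/2$ and supported in $|x|<r_0$. Normalize the pressure $p_\varepsilon$ of $U_\varepsilon$ to have zero mean on $r_0/2<|x|<r_0$, and set

$$\hat U_\varepsilon=\chi U_\varepsilon+e_d\int_{x_d}^\infty\nabla\chi\cdot U_\varepsilon\,dx_d,\qquad \hat p_\varepsilon=\chi p_\varepsilon .$$

By (R1), $U_\varepsilon\to0$ in $H^2$ on every annulus, so the integral term tends to zero in $H^2\subset L^\infty$. The estimates follow from (R1), the bound $|x||U_\varepsilon|\le C$, and the equation $\nabla p_\varepsilon=\Delta U_\varepsilon-U_\varepsilon\cdot\nabla U_\varepsilon$. ∎

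## 3. A collision of exponents for Jeffery–Hamel flows

In the half-plane, let $r=e^s$ and let $\theta\in J=(-\pi/2,\pi/2)$ be the angle from the inner normal. Write $u_r=\psi_\theta/r$ and $u_\theta=-\psi_s/r$. The unforced equations become

$$N(\psi):=\big((\partial_s-2)^2+\partial_\theta^2\big)\Delta\psi-\psi_\theta(\partial_s-2)\Delta\psi+\psi_s\partial_\theta\Delta\psi=0\tag{3.1}$$

in the strip $\Sigma=\mathbb R\times J$, with $\Delta=\partial_s^2+\partial_\theta^2$. The Jeffery–Hamel flows are the solutions $\Psi(\theta)$. For $F=\Psi'$, their equation is

$$F'''+4F'+2FF'=0.\tag{3.2}$$

We impose no boundary condition on $F$. With $z=\alpha-2$, one finds $N'(\Psi)(e^{\alpha s}\phi)=e^{\alpha s}P_F(\alpha)\phi$, where

$$P_F(\alpha)\phi=(\partial_\theta^2+z^2)(\partial_\theta^2+\alpha^2)\phi-z\big[(F\phi'-F'\phi)'+\alpha^2F\phi\big]+2(F'\phi)'.\tag{3.3}$$

This is a Fredholm operator of index zero from $H^4\cap H_0^2(J)$ to $L^2(J)$. If $F$ is even, it splits into a part $P_F^+$ on even functions and a part $P_F^-$ on odd functions. Put $\|\phi\|_\tau=\sum_{j\le4}(1+|\tau|)^{4-j}\|\phi^{(j)}\|_2$. For bounded real $\gamma$ and large $|\tau|$, $P_F(\gamma+i\tau)$ is a small perturbation of $(\partial_\theta^2-\tau^2)^2$, and so it is uniformly invertible in this norm.

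The goal of this section is the next result.

**Theorem 3.1.** *There is a smooth family $F_t$ of even solutions of (3.2), defined for $0\le t\le t_*$ with $t_*>1$, such that $F_0=0$. There are also smooth functions $\gamma^\pm(t)$, equal to $1$ at $t=0$ and constant near $t=1$, such that $P_t^\pm[\tau]:=P^\pm_{F_t}(\gamma^\pm(t)+i\tau)$ has the following properties.*

(a) *For all $t\in[0,1]$ and $\tau\in\mathbb R$,*
$$\|\phi\|_\tau\le C\|P_t^-[\tau]\phi\|_2\quad(\phi\text{ odd}),\qquad (1-t)\|\phi\|_\tau\le C\|P_t^+[\tau]\phi\|_2\quad(\phi\text{ even}).$$

(b) *There are $c>0$ and a real projection $\Pi$ of rank one such that, with a dot denoting $\partial_t$,*
$$\lim_{\eta\downarrow0}\ \sup_{\tau\in\mathbb R}\Big\|\eta\,\dot P_1^+[\tau]\,P^+_{1-\eta}[\tau]^{-1}+\frac{\eta}{\eta+c\tau^2}\,\Pi\Big\|_{L^2\to L^2}=0 .$$

The family begins with the sources $F\equiv\Phi$.

**Lemma 3.1.** *For $\Phi\ge0$, define $\gamma=\gamma_\Phi\in[1,2)$ by $(2-\gamma)(2-\gamma+\Phi)=1$. Then $P_\Phi(\gamma+i\tau)$ is invertible for all $\tau\in\mathbb R$.*

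*Proof.* Here $P_\Phi(\alpha)=(\partial_\theta^2+\Lambda)(\partial_\theta^2+\alpha^2)$, with $\Lambda=z(z-\Phi)$. Let $\phi$ be in the kernel. If $\tau=0$, then $\Lambda=1$. Writing $\phi=\sum c_je^{2ij\theta}$ and testing with $\phi$ gives $\sum(4j^2-1)(4j^2-\gamma^2)|c_j|^2=0$. All the coefficients are positive, so $\phi=0$.

If $\tau\ne0$, set $g=\phi''+\alpha^2\phi$ and $h=\phi''+\Lambda\phi$. Then $g''=-\Lambda g$ and $h''=-\alpha^2h$, and $g,h$ have the same Cauchy data at both ends. Computing $\operatorname{Im}[g'\bar g]$ in two ways gives $\operatorname{Im}\Lambda\,\|g\|_2^2=\operatorname{Im}(\alpha^2)\|h\|_2^2$. The two imaginary parts have opposite signs. Hence $g=0$, and so $\phi=0$. ∎

Next, we superpose an oscillation on a strong source. For large $\Phi$, let $k=\sqrt{2\Phi+4}$ and

$$F=F_{\Phi,\beta}=\Phi+\sqrt\Phi\,y,\qquad y''+k^2y+\sqrt\Phi\,y^2=0,\quad y(0)=\beta,\quad y'(0)=0.$$

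This is an even solution of (3.2). The functions $c_\pm=(y\pm y'/(ik))e^{\mp ik\theta}$ satisfy

$$c_\pm'=\pm\frac{i\sqrt\Phi}{4k}\big(c_+e^{ik\theta}+c_-e^{-ik\theta}\big)^2e^{\mp ik\theta}.$$

Only odd multiples of $k\theta$ occur. One integration by parts and a continuation argument give $c_\pm=\beta+O(1/k)$ on $J$, locally uniformly in $\beta\in\mathbb C$. Therefore

$$\rho:=F/\Phi=1+O(1/k),\qquad b:=F'/F=-\sqrt2\,\beta\sin k\theta+O(1/k).\tag{3.4}$$

Put $\phi=F\xi$ and $z=-\mu/\Phi$. By (3.2), $\phi'''+4\phi'+2F'\phi=F\xi'''+3(F'\xi')'+4F\xi'$. Since $z^2+\alpha^2=4+2z\alpha$, (3.3) becomes

$$
\begin{aligned}
\Phi^{-1}P_F(\alpha)(F\xi)&=M'+\alpha^2\rho\,(z^2+\mu\rho)\xi,\\
M&:=\rho\xi'''+3(\rho'\xi')'+4\rho\xi'+2z\alpha(\rho\xi)'+\mu\rho^2\xi'.
\end{aligned}\tag{3.5}
$$

With $Z=\xi''+3b\xi'$, the homogeneous equation is the first-order system

$$
\begin{aligned}
\xi''&=Z-3b\xi',\\
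Z'&=M/\rho-(4+3b^2+\mu\rho+2z\alpha)\xi'-2z\alpha b\,\xi,\\
M'&=-\alpha^2\rho(z^2+\mu\rho)\xi
\end{aligned}\tag{3.6}
$$

for $(\xi,\xi',Z,M)$. Its even solutions are parametrized by $(\xi,Z)(0)$, and its odd ones by $(\xi',M)(0)$. Let $\mathsf M^\pm_\Phi(\mu,\beta)$ be the matrices sending these parameters to $(\xi,\xi')(\pi/2)$, and let $E_\Phi^\pm=\det\mathsf M_\Phi^\pm$. These functions are holomorphic, and $P_F^\pm(2-\mu/\Phi)$ is invertible exactly when $E^\pm_\Phi\ne0$.

**Lemma 3.2.** (a) *As $\Phi\to\infty$, $\mathsf M_\Phi^\pm$ converges, locally uniformly in $\mathbb C^2$, to the corresponding matrix $\mathsf M^\pm_\infty$ of*

$$\xi''''+(4+\kappa+\mu)\xi''+4\mu\xi=0,\qquad\kappa=3\beta^2.\tag{3.7}$$

(b) *Suppose that $E^\pm_\Phi(\mu,\beta)=0$ along a sequence with $\Phi\to\infty$, $\beta$ real and bounded, and $\operatorname{Re}\mu$ bounded. Then $\mu$ is bounded.*

*Proof.* By (3.4), the coefficients of (3.6) are bounded, $b\rightharpoonup0$ and $b^2\rightharpoonup\beta^2$. The solutions are uniformly Lipschitz, so we can pass to the limit in the integrated system. This proves (a).

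For (b), suppose that $|\mu|\to\infty$, and take a solution $\xi\in H_0^2$ with $\|\xi\|_2=1$. Testing (3.5) with $\zeta\in H^2_0$ gives

$$\int_J\Big[\rho\xi''\bar\zeta''+\rho'(\xi''\bar\zeta'+3\xi'\bar\zeta'')-4\rho\xi'\bar\zeta'-2z\alpha(\rho\xi)'\bar\zeta'+z^2\alpha^2\rho\xi\bar\zeta-\mu\rho^2(\xi'\bar\zeta'-\alpha^2\xi\bar\zeta)\Big]=0.\tag{3.8}$$

Let $\tau=\operatorname{Im}z$. Since $\operatorname{Re}z=O(1/\Phi)$,

$$\operatorname{Re}(z\alpha)=-\tau^2+o(1),\qquad \operatorname{Re}(z^2\alpha^2)\ge-C\tau^2,\qquad \operatorname{Re}(\mu\alpha^2)\ge3\Phi\tau^2-C.$$

Take $\zeta=\xi$ and real parts. As $\rho'$ is bounded, Young's inequality and interpolation yield

$$\|\xi''\|_2^2+\Phi\tau^2\le C\|\xi'\|_2^2+C\le\tfrac12\|\xi''\|_2^2+C.$$

So $\xi$ is bounded in $H_0^2$ and $\alpha\to2$. Divide (3.8) by $\mu$ and pass to the limit. We get a nonzero $\xi\in H_0^2$ with $\xi''+4\xi=0$, which is impossible. ∎

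We also need a formula for the inverse. Fix a parity. Let $Vg$ solve the inhomogeneous equation with zero Cauchy data at $0$, let $\ell g\in\mathbb C^2$ be its value and derivative at $\pi/2$, and let $\Xi$ be the above parametrization of the homogeneous solutions. Then the inverse is $V-\Xi\,\mathsf M^{-1}\ell$, and $\ell$ is onto. Consequently, for (3.3) and for (3.7),

$$P^{-1}=\mathcal N/E,\quad\text{with $\mathcal N$ holomorphic, and of rank one wherever $\mathsf M$ has rank one.}\tag{3.9}$$

*Proof of Theorem 3.1.* **Step 1: the limit problem.** The quadratic form of (3.7) on $H_0^2(J)$ is

$$Q_{\mu,\kappa}(\xi)=\int_J\big(|\xi''|^2-(4+\kappa)|\xi'|^2\big)-\mu B(\xi),\qquad B(\xi)=\int_J\big(|\xi'|^2-4|\xi|^2\big).$$

It is affine in $(\mu,\kappa)$. We have $Q_{1,0}(\xi)=\pi\sum(4j^2-1)(4j^2-4)|c_j|^2$. This is positive definite, since no nonzero combination of $e^{\pm2i\theta}$ lies in $H_0^2$.

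On odd functions of $H_0^1$, $B\ge0$, with equality only for multiples of $\sin2\theta\notin H_0^2$. By compactness, for each $\kappa$ the form $Q_{\mu,\kappa}$ is positive definite on odd functions when $\mu$ is sufficiently negative.

On even functions, $B$ takes both signs, because $B(\cos^2\theta)<0$. Hence the real pairs $(\mu,\kappa)$ with $\kappa\ge0$ and $Q_{\mu,\kappa}\ge0$ on even functions form a compact set. Let $(\mu_*,\kappa_*)$ maximize $\kappa$ on it. Then $\kappa_*>0$, and $Q_{\mu_*,\kappa_*}$ has a nontrivial even kernel. The even solutions of (3.7) form a plane that contains a function $\cos p\theta\notin H^2_0$, with $p\in\mathbb C$. So this kernel is spanned by one function $\xi_*$.

For real parameters near $(\mu_*,\kappa_*)$, let $e(\mu,\kappa)$ be the minimum of $Q_{\mu,\kappa}(\xi_*+\xi)$ over the even $\xi$ orthogonal to $\xi_*$. This Schur complement is analytic, and $\partial_\kappa e=-\|\xi_*'\|_2^2<0$ at $(\mu_*,\kappa_*)$. Moreover,

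$$e(\mu,\kappa_*)=-(\mu-\mu_*)B(\xi_*)-c_0(\mu-\mu_*)^2+O(|\mu-\mu_*|^3),$$

where $c_0>0$ unless $B(\xi_*,\cdot)$ vanishes on the orthogonal complement. Maximality of $\kappa_*$ gives $e(\mu,\kappa_*)\le0$, so $B(\xi_*)=0$. Since $\xi_*''+4\xi_*\ne0$, it follows that $c_0>0$.

Let $\beta_*=\sqrt{\kappa_*/3}$. The inverse of (3.7) has a simple pole in $\kappa$. So (3.9) shows that $\partial_\beta E^+_\infty(\mu_*,\beta_*)\ne0$, where $E^\pm_\infty=\det\mathsf M^\pm_\infty$. The nearby zeros of $E^+_\infty$ thus form a holomorphic graph $\beta=h_\infty(\mu)$, with $h_\infty'(\mu_*)=0$ and $h_\infty''(\mu_*)<0$.

Fix $\mu_-$ such that $Q_{\mu_-,\kappa_*}$ is positive definite on odd functions. Consider the polygonal paths in the $(\mu,\beta)$-plane

$$\mathcal P^+:(1,0)\to(\mu_*,0)\to(\mu_*,\beta_*),\qquad \mathcal P^-:(1,0)\to(\mu_-,0)\to(\mu_-,\beta_*).$$

Along each one, $Q$ is positive definite on functions of the corresponding parity, except at the end of $\mathcal P^+$. Suppose that $E^\pm_\infty(\mu,\beta)=0$ and $(\operatorname{Re}\mu,\beta)\in\mathcal P^\pm$. Taking the real part of $Q_{\mu,\kappa}(\xi)=0$ shows that we are at the end of $\mathcal P^+$, and that $\xi$ is a multiple of $\xi_*$. Then (3.7) gives $(\mu-\mu_*)(\xi_*''+4\xi_*)=0$, so $\mu=\mu_*$.

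**Step 2: large $\Phi$.** By Lemma 3.2(a), the zeros of $E_\Phi^+$ in a fixed neighborhood of $(\mu_*,\beta_*)$ form a graph $\beta=h_\Phi(\mu)$, and $h_\Phi\to h_\infty$. On the real axis, $h_\Phi$ is real and has a nondegenerate maximum $\beta_\Phi$ at some $\mu_\Phi\to\mu_*$. Thus

$$\operatorname{Re}h_\Phi(\mu_\Phi+iy)\ge\beta_\Phi+c_1y^2\tag{3.10}$$

for small real $y$, uniformly in $\Phi$, with $c_1>0$. In the paths $\mathcal P^\pm$, replace $\mu_*,\beta_*$ by $\mu_\Phi,\beta_\Phi$, and the initial abscissa by $\Phi(2-\gamma_\Phi)$, which tends to $1$. By Lemma 3.2, Step 1 and (3.10), for large $\Phi$ the only zero of $E_\Phi^\pm$ with $(\operatorname{Re}\mu,\beta)$ on the corresponding new path is the zero $(\mu_\Phi,\beta_\Phi)$ of $E_\Phi^+$. There, $\mathsf M^+_\Phi$ has rank one. Fix such a $\Phi$.

The family first runs through the sources of strength $0$ to $\Phi$, with $\gamma^\pm$ given by Lemma 3.1. It then follows the two new paths, with $F=F_{\Phi,\beta}$ and $\gamma^\pm=2-\mu/\Phi$. We parametrize it smoothly, stopping at the corners, so that $\beta=\beta_\Phi+t-1$ near $t=1$.

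As a function of $(t,\tau)$ near $(1,0)$, $E^+_\Phi$ satisfies

$$E=\dot E(1,0)\,(1+o(1))\,\big(t-1-c\tau^2+O(\tau^3)\big),\qquad c=-\tfrac12\Phi^2h_\Phi''(\mu_\Phi)>0.$$

With (3.9), this proves (a) near $(1,0)$. Elsewhere, (a) follows from compactness and the bound for large $|\tau|$.

Differentiate $P\mathcal N=E\,I$ in $t$ at $(1,0)$, where $\mathcal NP=0$. This gives $\mathcal N\dot P\mathcal N=\dot E\mathcal N$. So $\Pi=\dot P\mathcal N/\dot E$, evaluated at $(1,0)$, is a projection of rank one. By (3.9), the expression in (b) is small when $\eta$ and $\tau$ are small. It is $O(\eta)$ when $|\tau|$ is bounded below. This proves (b). ∎

## 4. A reversing flow in the half-plane

**Theorem 4.1.** *There is a reversing flow for $d=2$.*

We obtain it by letting $t$ vary slowly with $s$. Let $\mathcal X=H^4\cap H_0^2(\Sigma)$. We need a standard freezing argument.

**Lemma 4.1.** *Let $\mathcal L_t$, for $t$ in a compact interval, be fourth-order operators on $\Sigma$ that preserve parity in $\theta$, with coefficients smooth in $(t,\theta)$ and independent of $s$. Let them act from $H^4(\Sigma)$, or from $\mathcal X$, into $L^2(\Sigma)$, on functions of a fixed parity. Suppose that they have right inverses $\mathcal R_t$ of norm at most $M$. If $\|t'\|_\infty$ is small enough, then $\mathcal L_{t(s)}$ has a right inverse of norm at most $CM$, where $C$ is an absolute constant.*

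*Proof.* Take cut-offs $\chi_j(s)=\chi(s/l-j)$ with $\sum\chi_j^2=1$ and $l\geq1$. Set $\mathcal R=\sum\chi_j\mathcal R_{t(jl)}\chi_j$. Then $\|\mathcal R\|\le CM$ and

$$\mathcal L_{t(s)}\mathcal R-I=\sum_j\big((\mathcal L_{t(s)}-\mathcal L_{t(jl)})\chi_j+[\mathcal L_{t(jl)},\chi_j]\big)\mathcal R_{t(jl)}\chi_j .$$

This has norm $O\big(M(l\|t'\|_\infty+1/l)\big)$. Choose $l$ large and then $\|t'\|_\infty$ small. ∎

*Proof of Theorem 4.1.* **Step 1: exact solutions.** Let $\Psi_t$ be the odd primitive of $F_t$. The operators $N'(\Psi_t):H^4_{\rm odd}(\Sigma)\to L^2_{\rm odd}(\Sigma)$, taken without boundary conditions, have uniformly bounded right inverses. Indeed, after a Fourier transform in $s$, we solve the Dirichlet problem for large $|\tau|$, and the Cauchy problem from $\theta=0$ for the remaining $\tau$.

Let $t(s)\in[0,t_*]$ be smooth and compactly supported, with $\epsilon=\|t'\|_{H^3(\mathbb R)}$ small. Then $N(\Psi_{t(s)})=O(\epsilon)$ in $L^2$, and the linearization at $\Psi_{t(s)}$ differs by $O(\epsilon)$ from the operator of Lemma 4.1. The quadratic part of $N$ is bounded from $H^4$ to $L^2$. So the contraction principle gives an odd $\psi\in H^4(\Sigma)$ with

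$$N(\psi)=0,\qquad\|\psi-\Psi_{t(s)}\|_{H^4}\le C\epsilon.\tag{4.1}$$

Its velocity $U$ satisfies $|x|^j\nabla^jU\in L^2(\mathbb R^2_+)$ for $j\le2$, and $|x||U|\to0$ at the origin and at infinity.

Stream functions identify $H(\mathbb R^2_+)$ with $e^sH_0^2(\Sigma)$, and $I+K_U$ with $N'(0)^{-1}N'(\psi)$. By Lemma 3.1, $N'(0):e^s\mathcal X\to e^sL^2$ is an isomorphism. The difference $N'(\psi)-N'(0)$ is of third order and is compact between these spaces. By elliptic regularity, $K_U^2$ maps $e^sH^2_0$ into $e^s\mathcal X$. Hence the invertibility and the index of $I+K_U$ can be determined in $e^s\mathcal X$.

**Step 2: two flows with opposite indices.** Choose $0\le q\in C_c^\infty(\mathbb R)$ such that the compact operator $q(1-c\,\partial_y^2)^{-1}$ on $L^2(\mathbb R)$ has exactly one eigenvalue in $[1,\infty)$, which is simple and larger than $1$. A suitable multiple of any bump function works, because $\sqrt q\,(1-c\,\partial_y^2)^{-1}\sqrt q$ is self-adjoint and, having a positive kernel, has a simple top eigenvalue.

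Let $\chi$ be a cut-off with values in $[0,1]$, equal to $1$ on $[-1,1]$. Set

$$t_0(s)=(1-\eta)\chi(s/L),\qquad t_1(s)=t_0(s)+\eta\,q(\sqrt\eta\,s).$$

Here $\eta$ is small, and $L$ is as large as needed in terms of $\eta$. Then $\|t_j'\|_{H^3}=O(\eta^{5/4})$. Let $\psi_0,\psi_1$ be the corresponding solutions (4.1).

Fix a parity, write $\gamma=\gamma^\pm$, and let $\varphi'(s)=\gamma(t_0(s))$. Since $\varphi-s$ is bounded, the weights $e^\varphi$ and $e^s$ define the same spaces. As operators from $\mathcal X$ to $L^2$,

$$\mathcal A_j:=e^{-\varphi}N'(\psi_j)e^\varphi=P_{F_{t_j(s)}}\big(\gamma(t_0(s))+\partial_s\big)+O(\eta^{5/4}),$$

with the coefficients written to the left of the derivatives. By Theorem 3.1(a) and Lemma 4.1, $\mathcal A_0$ has a right inverse of norm $O(1/\eta)$. Being Fredholm of index zero, it is invertible. Set

$$\mathcal B=P_{F_{1-\eta}}(\gamma(1)+\partial_s),\qquad \mathcal W=\eta\,q(\sqrt\eta\,s)\,\partial_tP_{F_t}(\gamma(1)+\partial_s)\big|_{t=1}.$$

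Then $\mathcal A_1-\mathcal A_0=\mathcal W+O(\eta^{5/4})$. The operator $\mathcal W\mathcal B^{-1}$ is compact, independent of $L$, and bounded uniformly in $\eta$. Moreover,

$$\mathcal W\mathcal A_0^{-1}-\mathcal W\mathcal B^{-1}=\mathcal W\mathcal B^{-1}(\mathcal B-\mathcal A_0)\mathcal A_0^{-1},\qquad \mathcal B-\mathcal A_0=\mathbf 1_{|s|>L}\,O(1)+O(\eta^{5/4}).$$

By compactness, $\|\mathcal W\mathcal B^{-1}\mathbf 1_{|s|>L}\|\to0$ as $L\to\infty$. Hence, for large $L$,

$$\mathcal A_1\mathcal A_0^{-1}=I+\mathcal W\mathcal B^{-1}+O(\eta^{1/4}).$$

On odd functions, $\mathcal W\mathcal B^{-1}=O(\eta)$, so the index is $+1$. On even functions, apply the unitary dilation $y=\sqrt\eta\,s$. By Theorem 3.1(b), the operator converges in norm to

$$I-q(1-c\,\partial_y^2)^{-1}\otimes\Pi ,$$

which is invertible with index $-1$. Therefore, for small $\eta$, both linearizations are invertible and their indices are opposite. Let $U$ be the velocity with index $-1$.

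**Step 3: removal of the vertex.** As $h\downarrow0$, $\|x_2(U(\cdot+he_2)-U)\|_\infty\to0$, because $|x||U|\to0$ at the origin and at infinity. By (2.1), $U(\cdot+he_2)$ satisfies (R2) for small $h$. It is smooth in the closed half-plane by interior regularity. It satisfies (R1) because the norms $\||x|^j\nabla^jU(\cdot+he_2)\|_2$, $j\le2$, are finite and scale invariant. ∎

## 5. A reversing flow in the half-space

**Theorem 5.1.** *There is a reversing flow for $d=3$.*

*Proof.* We bend the planar reversing flow $U$ into a thin ring. Let $(r,\vartheta,x_3)$ be cylindrical coordinates, and let $y=(r-1,x_3)$. Take $\hat U_\varepsilon$ from Lemma 2.3 with $r_0=1/2$, and define the solenoidal field

$$W^\varepsilon=r^{-1}\big(\hat U_{\varepsilon,1}(y)\,e_r+\hat U_{\varepsilon,2}(y)\,e_3\big).$$

Since $r^{-1}=1+O(|y|)$ and $|y||\hat U_\varepsilon|\le C$, the residual $g^\varepsilon=-\Delta W^\varepsilon+W^\varepsilon\cdot\nabla W^\varepsilon+\nabla\hat p_\varepsilon$ satisfies $|y||g^\varepsilon|\le Cm_\varepsilon(y)$. Hence

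$$\|x_3g^\varepsilon\|_2\le C,\qquad\|x_3g^\varepsilon\|_{3/2}\to0,\qquad\|x_3W^\varepsilon\|_q\to0\quad(q<\infty).\tag{5.1}$$

**Step 1: the Fourier modes.** Let $H_0\subset H(\mathbb R^3_+)$ be the subspace of axisymmetric fields. For $m\ge1$, let $H_m$ consist of the complex fields whose cylindrical components are proportional to $e^{im\vartheta}$. We claim that, for each fixed $m$ and small $\varepsilon$, $I+K_{W^\varepsilon}$ is uniformly invertible on $H_m$, and that its index on $H_0$ is $-1$.

We apply Lemma 2.1 with $H_\infty=H(\mathbb R^2_+)\times\dot H_0^1(\mathbb R^2_+)$. To a compactly supported smooth pair $(v,h)$ we associate the field

$$(2\pi)^{-1/2}e^{im\vartheta}(v_1e_r+he_\vartheta+v_2e_3),$$

with $v,h$ evaluated at $y/\varepsilon$. Its divergence is $O(\varepsilon)$ in $L^2$. By the solvability of the divergence equation, its orthogonal projection onto $H_m$ differs from it by $O(\varepsilon)$. This projection is $\iota_\varepsilon(v,h)$.

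Given a bounded sequence in $H_m$, view its cylindrical components as functions of $y/\varepsilon$. Along a subsequence they converge, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to an element of $H_\infty$. In the form $(K_{W^\varepsilon}w,v)$, the terms without a meridional derivative are bounded by $C\|x_3W^\varepsilon\|_3\|w/x_3\|_2\|v\|_6\to0$. By Hardy's inequality, the region $|y|>R\varepsilon$ contributes at most $C\sup_{|x|>R}|x||U|+o(1)$. So the forms converge to that of $K_U\oplus S$, where $(Sh,h')=-\int h\,U\cdot\nabla h'$. The operator $S$ is compact and skew-adjoint, so $I+S$ is invertible with index $+1$. The claim follows.

**Step 2: an exact solution.** We use the $L^q$ theory of the Stokes problem in the half-space [7, Sect. IV.3]. If a force $g$ lies in the homogeneous spaces $\dot W^{-1,2}$ and $\dot W^{-1,3/2}$, then its solution in $H(\mathbb R^3_+)$ satisfies $\|\nabla w\|_{3/2}+\|p\|_{3/2}\le C\|g\|_{-1,3/2}$. Let

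$$\mathcal Z=\{w\in H_0:\nabla w\in L^{3/2}\}\subset L^3\cap L^6 .$$

For axisymmetric $g$, let $w=T_\varepsilon g$ solve the problem linearized at $W^\varepsilon$. By Step 1 and the bound $\|W^\varepsilon\otimes w\|_{3/2}\le\|x_3W^\varepsilon\|_6\|w/x_3\|_2$,

$$\|\nabla w\|_2\le C\|g\|_{-1,2},\qquad\|\nabla w\|_{3/2}\le C\|g\|_{-1,3/2}+o(1)\|g\|_{-1,2}.$$

By (5.1) and Hardy's inequality, $T_\varepsilon g^\varepsilon$ is bounded in $L^6$ and tends to zero in $L^3$, hence also in $L^4$. The equation

$$w=-T_\varepsilon\big(g^\varepsilon+\operatorname{div}(w\otimes w)\big)$$

is therefore a uniform contraction in a small ball of axisymmetric fields of $L^3\cap L^4$. Its solution $w^\varepsilon\in\mathcal Z$ depends continuously on $\varepsilon$ and tends to zero in $L^3$. The field $W^\varepsilon+w^\varepsilon$ solves the unforced equations, and by (2.1) the claim of Step 1 holds for it too.

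**Step 3: all modes at once.** Let $\mathcal Y$ be the space of axisymmetric solenoidal fields in $H^1(\mathbb R^3_+)$ that vanish for $|x|>2$. Let $\mathcal M$ be the set of $(W,w)\in\mathcal Y\times\mathcal Z$ such that $V=W+w$ solves the unforced equations and $I+K_V$ is invertible on $H_0$.

The equations define a quadratic map $\mathcal Y\times\mathcal Z\to\mathcal Z$, whose derivative in $w$ is $I+K_V$. Since $V\in L^3$, $K_V$ is compact on $\mathcal Z$. So this derivative is invertible at the points of $\mathcal M$. Thus $\mathcal M$ is an analytic Banach manifold, locally parametrized by $W$. The curve $(W^\varepsilon,w^\varepsilon)$, for small $\varepsilon$, lies in one component $\mathcal M_0$, on which the index on $H_0$ is $-1$.

Fix $m\ge1$. The points of $\mathcal M_0$ where $I+K_V$ is singular on $H_m$ are locally the zeros of an analytic function. By Step 2 they do not fill $\mathcal M_0$, so they form a closed nowhere dense set. By Baire's theorem, at some point of $\mathcal M_0$ the operator $I+K_V$ is injective on every $H_m$, and hence invertible on $H(\mathbb R_+^3)$. This is an open condition, so we may take $W$ smooth. Then $V$ is smooth up to the boundary.

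On $H_0^\perp$, the generalized eigenspaces of the negative eigenvalues of $K_V$ are real representations of $SO(2)$ without fixed vectors. They have even dimension. This proves (R2).

**Step 4: decay.** We have $V\in L^3$ and $\nabla V,p\in L^{3/2}$, and these norms are scale invariant. So, on the annulus $1/4<|x|<4$, the corresponding norms of $(V_\varepsilon,p_\varepsilon)$ tend to zero. Also, $V_\varepsilon$ vanishes on the flat boundary of this annulus for small $\varepsilon$. Let $\chi$ be a radial cut-off supported there. Since $L^{3/2}\subset H^{-1}$ locally, the energy estimate for the Stokes system satisfied by $\chi V_\varepsilon$ gives

$$\|\nabla(\chi V_\varepsilon)\|_2\le C\|V_\varepsilon\|_{L^3(\operatorname{supp}\chi)}\|\chi V_\varepsilon\|_6+o(1).$$

The first term on the right is absorbed. On successively smaller annuli, the local Stokes estimates then give $V_\varepsilon\to0$ in $W^{2,3/2}$ and in $H^2$. Finally, by scaling, the integral of $|x|^{2j}|\nabla^jV_\varepsilon|^2$ over $R<|x|<2R$ is at most $CR$ for $j\le2$. Summing over dyadic $R\le1$ completes the proof of (R1). ∎

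## 6. Prescribing the normal velocity

Near a boundary point, let $y'$ be the arclength if $d=2$, and isothermal coordinates if $d=3$. The metric of $\partial\Omega$ is then $\ell^{-2}|dy'|^2$, with $\ell(y')>0$. Extend $y'$ along the normals, and put $y_d=\ell\,\delta$. The Euclidean metric becomes

$$g_{ij}=\ell^{-2}\big(\delta_{ij}+O(y_d)\big).\tag{6.1}$$

Throughout this section, $\Gamma\subset\partial\Omega$ is a small open box in the coordinates $y'$.

**Theorem 6.1.** *Suppose that $a$ carries $(k_1,\dots,k_n)$. For every $\phi\in C_c^\infty(\Gamma)$ with $\int_\Gamma\phi=0$, there is a field $a'\in C_c^\infty(\Gamma)$ with $a'\cdot\mathbf n=\phi$ such that $a+a'$ carries $(k_1,\dots,k_n)$.*

The proof uses a periodic flow that is tangent to the wall and transports a nonzero flux along it. Let $(X,Y)\in(\mathbb R/2\pi\mathbb Z)\times(0,\infty)$ be variables in the directions $e_1$ and $e_d$. A bar denotes the mean in $X$. For $0<\gamma<1$, let $\mathcal E^m_\gamma=e^{-\gamma Y}H^m$. The problem

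$$-\Delta w+\nabla q=g,\qquad\operatorname{div}w=0,\qquad w_d|_{Y=0}=0$$

has a bounded solution operator $\mathcal S:\mathcal E_\gamma^m\to\mathcal E_\gamma^{m+2}$, with $q\in\mathcal E_\gamma^{m+1}$. On the nonzero Fourier modes, whose decay rates are at least $1$, we solve the Dirichlet problem. On the zero mode, we take $\bar w_d=0$ and integrate from $Y=\infty$.

**Lemma 6.1.** *For small $|\lambda|$, there are planar solutions $(v_\lambda,q_\lambda)$ of the unforced Navier–Stokes equations that are analytic in $\lambda$ with values in every $\mathcal E^m_{1/2}$, vanish at $\lambda=0$, are tangent to $Y=0$, and satisfy $\int_0^\infty v_{\lambda,1}\,dY=\lambda^3$.*

*Proof.* Write $\nabla^\perp\psi=(\psi_Y,-\psi_X)$, and start from the Stokes flow with stream function

$$\psi_1=Ye^{-Y}\sin X+Ye^{-2Y}\cos2X.$$

By the implicit function theorem and a bootstrap, the equation $v=\epsilon\nabla^\perp\psi_1-\mathcal S\operatorname{div}(v\otimes v)$ has a small solution, analytic in $\epsilon$. Its flux $\mathcal Q=\int_0^\infty v_1\,dY$ does not depend on $X$. The mean of the first equation gives $\partial_Y\bar v_1=\overline{v_1v_d}$. Hence

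$$\mathcal Q=-\int_0^\infty Y\,\overline{v_1v_d}\,dY.$$

Since $\overline{\psi_{1X}\psi_{1Y}}=0$, there is no term of order $\epsilon^2$ in $\mathcal Q$, and the second-order term of $v$ has zero mean. That term is $\nabla^\perp\psi_2$, where $\psi_2=\psi_{2Y}=0$ at $Y=0$ and

$$\Delta^2\psi_2=\psi_{1Y}\Delta\psi_{1X}-\psi_{1X}\Delta\psi_{1Y}=(3-4Y)e^{-3Y}\cos X-e^{-2Y}\sin2X+\cdots .$$

The dots stand for the Fourier modes $3$ and $4$. Thus

$$\psi_2=\tfrac1{64}\big[(3-2Y)e^{-Y}-(3+4Y)e^{-3Y}\big]\cos X-\tfrac1{32}Y^2e^{-2Y}\sin2X+\cdots .$$

After an integration by parts, the coefficient of $\epsilon^3$ in $\mathcal Q$ is $-\int_0^\infty\overline{\psi_2(\psi_{1X}+2Y\psi_{1XY})}\,dY$, where

$$\psi_{1X}+2Y\psi_{1XY}=(3Y-2Y^2)e^{-Y}\cos X-2(3Y-4Y^2)e^{-2Y}\sin2X.$$

This coefficient equals $-\frac12\big(\frac3{1024}-\frac3{2048}\big)=-\frac3{4096}\neq0$. So $\lambda=\mathcal Q^{1/3}$ is an analytic change of parameter. ∎

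Let $\omega=\ell^{2-d}$. To a field $\mathcal V(y)$ we associate the field $\mathcal T\mathcal V$ in $\Omega$ with contravariant components $\mathcal V_i/\sqrt{\det(g_{ij})}$. It is solenoidal if $\operatorname{div}_y\mathcal V=0$, and its inward flux through the wall is $\mathcal V_d\,dy'$.

**Lemma 6.2.** *There is $\lambda_0>0$, depending only on $\Omega$ and the chart, with the following property. Suppose that $a$ carries $(k_1,\dots,k_n)$, that $\lambda\in C_c^\infty(\Gamma)$ satisfies $|\lambda|\le\lambda_0$, and that $j<d$. Then there is $a'\in C_c^\infty(\Gamma)$, with inward flux $\partial_j(\omega\lambda^3)\,dy'$, such that $a+a'$ carries $(k_1,\dots,k_n)$.*

*Proof.* We may take $j=1$. Let $A$ be a smooth solenoidal extension of $a$. For $V=\mathcal T(\omega v)$, consider

$$\mathcal G=-\Delta V+\operatorname{div}(V\otimes V+A\otimes V+V\otimes A)+\nabla(\ell^2q).$$

By (6.1), its contravariant components are $\ell^4[-\Delta_yv+\operatorname{div}_y(v\otimes v)+\nabla_yq]$ plus smooth multiples of

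$$y_d\,\partial^2v,\quad\partial v,\quad v,\quad y_d\,v\,\partial v,\quad v\,v,\quad y_d\,\partial q,\quad q .$$

For large $k$, we take

$$v=kv^0+v^1,\qquad q=k^2q^0+kq^1,\qquad(v^0,q^0)=(v_{\lambda(y')},q_{\lambda(y')}).$$

The profiles depend on $(y',X,Y)$ and are evaluated at $X=ky_1$, $Y=ky_d$. The terms of order $k^3$ in $\mathcal G$ vanish by Lemma 6.1. Those of order $k^2$ vanish if, in the variables $(X,Y)$,

$$-\Delta v^1+\operatorname{div}(v^0\otimes v^1+v^1\otimes v^0)+\nabla q^1=g^1 .$$

Here $g^1$ is determined by $v^0,q^0,A$. It is smooth in $y'$ with values in every $\mathcal E^m_{1/4}$, and it vanishes for $y'\notin\operatorname{supp}\lambda$. We look for

$$v^1=\tilde v+e_d\,\omega^{-1}\int_Y^\infty\partial_{y_1}(\omega v_1^0)\,dY,\tag{6.2}$$

with $\tilde v$ in the range of $\mathcal S$. If $\lambda_0$ is small, a Neumann series provides $\tilde v$, with the same regularity and support as $g^1$. Then $|\mathcal G|\le Cke^{-ky_d/8}$, so $\|\delta\,\mathcal G\|_2\to0$.

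It remains to make the field solenoidal. Let $\chi(y_d)$ be a cut-off equal to $1$ near $0$, and let $\chi_0(y_d)$ have integral $1$ on $(0,\infty)$, both supported in the chart. With primes on vectors denoting tangential components, define

$$\mathcal V'=\chi\,\omega v'-\chi_0\,h_k(y'),\qquad\mathcal V_d=\int_{y_d}^\infty\operatorname{div}_{y'}\mathcal V'\,dy_d,$$

where $h_k$ is chosen so that $\int_0^\infty\mathcal V'\,dy_d=\omega\lambda^3e_1$. Then $V_k=\mathcal T\mathcal V$ is smooth and solenoidal, its trace is supported in $\Gamma$, and its inward flux is exactly $\partial_1(\omega\lambda^3)\,dy'$.

Up to exponentially small terms, $h_k=k^{-1}\omega\int_0^\infty\tilde v'\,dY$. The first component of this integral does not depend on $X$, because $\tilde v$ is solenoidal and tangent to $Y=0$. Thus $h_k$ and $\operatorname{div}_{y'}h_k$ are $O(1/k)$, with bounded gradients. Using (6.2), we obtain

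$$\mathcal V=\chi\,\omega v+E_k,\qquad|E_k|\le C/k,\qquad|\nabla E_k|\le C.$$

Since $|v|\le Ck$, the error $E_k$ contributes bounded terms to the tensor in Lemma 2.2(ii). The main part is controlled by $\|\delta\,\mathcal G\|_2$ and Hardy's inequality. So (ii) holds. Finally, $V_k\to0$ locally uniformly in $\Omega$, and $\delta|V_k|\le C_0\lambda_0+O(1/k)$, where $C_0$ depends only on the chart. For small $\lambda_0$ and large $k$, (2.1) gives $\|K_{V_k}\|\le1/2$. Lemma 2.2 applies with $\sigma=1$. ∎

*Proof of Theorem 6.1.* The required inward flux has zero integral and compact support in a box. Hence it equals $\sum_{j<d}\partial_j(\omega G_j)\,dy'$ for some $G_j\in C_c^\infty(\Gamma)$. If $\chi\in C_c^\infty(\Gamma)$ equals $1$ on their supports, then

$$6G_j=(G_j+\chi)^3+(G_j-\chi)^3-2G_j^3 .$$

Each cube $\lambda^3$ is the sum of $m^3$ copies of $(\lambda/m)^3$. So $G_j$ is a finite sum of cubes of functions in $C_c^\infty(\Gamma)$ bounded by $\lambda_0$. Apply Lemma 6.2 to them one after another. This is possible because $\lambda_0$ does not depend on the datum. ∎

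## 7. The multiplicity result

We can now state and prove the main theorem.

**Theorem 7.1.** *Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded domain of class $C^\infty$, and let $\Gamma$ be a nonempty open subset of $\partial\Omega$. Let $\nu>0$, let $f\in H^{-1}(\Omega)$, and let $a_0$ be a datum. For every $n\ge1$, there is $a_1\in C_c^\infty(\Gamma;\mathbb R^d)$ with $a_1\cdot\mathbf n=0$ such that:*

(a) *problem (1.1) with $a=a_0+a_1$ has at least $n$ solutions;*

(b) *the same holds for all $(\tilde\nu,\tilde f,\tilde a)$ sufficiently close to $(\nu,f,a)$ in $\mathbb R\times H^{-1}(\Omega)\times H^{1/2}(\partial\Omega)$ with $\int_{\partial\Omega}\tilde a\cdot\mathbf n=0$.*

*In particular, for $f=0$ and $a_0=0$, a tangential motion of $\Gamma$ alone sustains at least $n$ steady flows in $C^\infty(\bar\Omega)$.*

The proof iterates the next lemma.

**Lemma 7.1.** *If $a$ carries $(k_1,\dots,k_n)$, there is $a'\in C_c^\infty(\Gamma)$, with zero flux, such that $a+a'$ is a datum carrying $(-k_1,\dots,-k_n)$.*

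*Proof.* Choose Cartesian coordinates centered at a point of $\Gamma$, in which $\Omega$ is locally $\{x_d>h(x')\}$, with $h(0)=0$ and $\nabla h(0)=0$. Let $\Theta(x)=(x',x_d+h(x'))$. Take a reversing flow $U$ from Theorem 4.1 or 5.1, truncate it by Lemma 2.3 with $r_0$ small, and set

$$V^\varepsilon=(D\Theta\,\hat U_\varepsilon)\circ\Theta^{-1}.$$

Since $\det D\Theta=1$, this field is solenoidal. Its trace is supported in a connected piece of $\Gamma$ and has zero flux. We verify the hypotheses of Lemma 2.2. Condition (i) follows from Lemma 2.3.

Since $D\Theta=I+O(|x|)$, the residual $g^\varepsilon$ of the pair $(V^\varepsilon,\hat p_\varepsilon\circ\Theta^{-1})$ in the unforced equations satisfies $|x|\,|g^\varepsilon\circ\Theta|\le Cm_\varepsilon$. Hence $\|\delta g^\varepsilon\|_2\le C$. Also, $\|A\otimes V^\varepsilon\|_2\le C\|m_\varepsilon\|_2$. By Hardy's inequality, (ii) holds.

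For (iii), we apply Lemma 2.1 with $H_\infty=H(\mathbb R^d_+)$ and $\iota_\varepsilon\phi=\varepsilon^{1-d/2}\phi(\cdot/\varepsilon)$, for compactly supported solenoidal $\phi$. Let $w^\varepsilon$ be bounded in $H(\Omega)$, and extend it by zero. Along a subsequence, $\varepsilon^{d/2-1}w^\varepsilon(\varepsilon\,\cdot)$ converges to an element of $H(\mathbb R_+^d)$, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. In the rescaled form of $K_{V^\varepsilon}$, the coefficient $\varepsilon V^\varepsilon(\varepsilon\,\cdot)$ is bounded and converges to $U$ pointwise in $\mathbb R^d_+$. By Hardy's inequality, the region $|x|>R$ contributes at most $C\sup_{|x|>R/2}|x||U|+o(1)$. So the forms converge to that of $K_U$. By (R2), condition (iii) holds with $\sigma=-1$. ∎

*Proof of Theorem 7.1.* Shrink $\Gamma$ to a coordinate box as in Section 6. We claim that, for every $n$, some datum $a^{(n)}$ with $a^{(n)}-a_0\in C_c^\infty(\Gamma)$ carries $n$ nonzero integers with sum $1$.

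For $n=1$, take $a_0$ and use (2.2). Suppose that $a^{(n)}$ carries such integers $(k_1,\dots,k_n)$. Lemma 7.1 provides a datum $a^{(n+1)}$ and sets $O_1,\dots,O_n$ with degrees $-k_1,\dots,-k_n$, whose sum is $-1$. By (2.2) and additivity, the degree in $B_R\setminus\bigcup\overline{O_i}$ equals $2$ for large $R$. Thus $a^{(n+1)}$ carries $(-k_1,\dots,-k_n,2)$, and the claim follows.

Now apply Theorem 6.1 to $a^{(n)}$, with $\phi=-(a^{(n)}-a_0)\cdot\mathbf n$. We obtain a datum $a=a_0+a_1$, with $a_1\in C_c^\infty(\Gamma)$ tangential, that carries $n$ nonzero integers. Each of the $n$ disjoint sets contains a solution, which proves (a).

After scaling, a change of $\nu$ is a change of $(f,a)$. A small perturbation of $a$ with zero total flux has a small solenoidal extension in $H^1(\Omega)$. So the perturbations in (b) change $\mathcal F_A$ by a uniformly small amount on bounded sets, and they preserve the $n$ degrees. This proves (b). ∎

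**Remark 7.1.** Multiplicity cannot hold for all large data, since the rigid rotation of a disk is the only solution with its boundary values at every speed (see [8]). In Theorem 7.1, the field $a_1$ depends on $n$, and the proof gives no estimate of its size. We do not know whether arbitrarily many of the flows can be made stable, or whether one smooth tangential datum can have an unbounded number of solutions as $\nu\downarrow0$.
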